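\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\mc}{\mathcal}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\numberwithin{equation}{section}

\title[Non-characteristic blowup points]{Openness of the non-characteristic set for subconformal wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study blowup surfaces of the focusing wave equation
\[ (\partial_t^2-\Delta_x)u=|u|^{p-1}u,\quad x\in\R^N,\quad 1<p<\tfrac{N+3}{N-1}, \]
without symmetry assumptions. For $N=1$, Merle and Zaag showed that the set of non-characteristic points is open. We prove that this fails for every $N\geq3$ and every subconformal $p$. For $N=2$ and $3\leq p<5$ we prove that the set is always open and that the blowup profile on it is a boosted ODE profile, except at isolated points.
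\end{abstract}

\maketitle

\section{Introduction}

This paper concerns real solutions of the focusing wave equation
\begin{equation}\label{eq:main}
\Box u:=(\partial_t^2-\Delta_x)u=F(u):=|u|^{p-1}u,\qquad 1<p<\tfrac{N+3}{N-1},
\end{equation}
with data in $H^1\times L^2(\R^N)$. Throughout, $a:=\frac{2}{p-1}$, so that $a>\frac{N-1}{2}$. The basic example of blowup is $\kappa(-t)^{-a}$, where $\kappa^{p-1}=a(a+1)$. We call this function, its Lorentz transforms, and their negatives the \emph{ODE profiles}.

A solution that is not global has a maximal development $\{t<T(x)\}$ with a $1$-Lipschitz function $T$, see \cite{Ali95}. A point $x_0$ is \emph{non-characteristic} if
\[ T(x)\geq T(x_0)-\delta|x-x_0| \]
for some $\delta<1$ and all $x$ near $x_0$, and \emph{characteristic} otherwise. Let $\mc R$ be the set of non-characteristic points, and let $\mc R_0\subset\mc R$ consist of those at which the rescaled solution converges to an ODE profile (see Section \ref{sec:sim}).

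For $N=1$, Merle and Zaag \cite{MZ07,MZ08} proved that $\mc R=\mc R_0$, that $\mc R$ is open, and that $T$ is $C^1$ on $\mc R$. Their proof rests on a classification of self-similar solutions, which is not available for $N\geq2$. In higher dimensions they showed that $\mc R_0$ is open \cite{MZ15,MZ16}. To our knowledge, it has remained unknown whether $\mc R$ is open. Our main result is the following.

\begin{theorem}\label{thm:main}
\begin{enumerate}
\item[(i)] Let $N=2$ and $3\leq p<5$. For every blowup solution of Eq.~\eqref{eq:main}, each $x_0\in\mc R$ has a punctured neighborhood contained in $\mc R_0$. In particular, $\mc R$ is open and the points of $\mc R\setminus\mc R_0$ are isolated.
\item[(ii)] Let $N\geq3$ and $1<p<\frac{N+3}{N-1}$. There are compactly supported data in $H^1\times L^2(\R^N)$ and a unit vector $\omega$ such that $0$ is non-characteristic whereas $\lambda\omega$ is characteristic for all $\lambda\in(0,1]$. In particular, $\mc R$ is not open.
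\end{enumerate}
\end{theorem}

We add three comments.
\begin{itemize}
\item Part (i) includes the cubic equation in the plane. It makes no assumption on the sign or size of the data, or on the profile at $x_0$.
\item The exceptional points in part (i) do occur, and $T$ need not be differentiable there (Proposition \ref{prop:conical}). Thus $\mc R\neq\mc R_0$ is possible, as expected in \cite{MZ15}, and the $C^1$ part of the one-dimensional theorem fails already in the plane.
\item The only subconformal case that the theorem leaves undecided is $N=2$, $1<p<3$. We do not treat the conformal power.
\end{itemize}

The regularity of blowup surfaces was first studied by Caffarelli and Friedman \cite{CF86}, who obtained $C^1$ spacelike surfaces for $N\leq3$ under positivity and monotonicity conditions on the data. Radial solutions away from the origin behave as in one dimension \cite{MZ11}. A genuinely two-dimensional characteristic point is constructed in \cite{MZ18}. Solutions with a prescribed spacelike blowup surface, and their stability, are treated in \cite{CMZ19,KL26}. See \cite{Zaa26} for a recent survey. The closest results to ours are those of \cite{MZ15,MZ16}, which we use as a tool.

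Our approach is to analyze self-similar solutions \emph{outside} the backward lightcone, without classifying them. In the plane, a Pohozaev identity shows that a self-similar solution has no zeros on the lightcone if $p\geq3$. It therefore has a fixed sign in the exterior, however it oscillates inside. We then use Levine's concavity method \cite{Lev74} and a monotonicity argument in the spirit of \cite{CF86} to show that its blowup surface has no characteristic points.

In three dimensions we construct a self-similar solution that blows up to $+\infty$ along some rays and to $-\infty$ along others. A dimension reduction argument, as in \cite{Fed70}, then yields a characteristic ray. The profile solves an elliptic equation on hyperbolic space. For other nonradial solutions of that equation see \cite{MM26} and the references there. Ours consists of a central bump and three nearby rings of bumps. The gluing scheme follows the crown solutions of del Pino, Musso, Pacard, and Pistoia \cite{DMPP11} for the Yamabe equation and their versions with several rings by Medina and Musso \cite{MeMu20}. For our purpose it is essential that the rings have different signs.

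\subsection{Notations}
Spacetime points are $X=(t,x)$, and $\langle X,X'\rangle:=tt'-x\cdot x'$. We write $u[t]:=(u(t),\partial_tu(t))$, $\partial$ for the spacetime gradient, and $B_R$ for the ball of radius $R$ about $0$ in $\R^N$. For $\epsilon\geq0$ we set
\[ \Gamma_\epsilon:=\{t<0,\ |x|<(1+\epsilon)|t|\},\qquad \Gamma:=\Gamma_0. \]
Unless a degree is specified, \emph{homogeneous} means $U(\lambda X)=\lambda^{-a}U(X)$ for $\lambda>0$. The relation $f\lesssim g$ means $f\leq Cg$. We often use $ap=a+2$.

\section{Homogeneous solutions and hyperbolic geometry}

The hyperboloid $\Hy:=\{X\in\Gamma:\langle X,X\rangle=1\}$ is hyperbolic $N$-space. For $z\in\Hy$ put $c_z(X):=\langle z,X\rangle$. On $\Hy$ this is the hyperbolic cosine of the distance to $z$. We fix $z_0:=(-1,0)$. In the coordinates $X=(1-|y|^2)^{-1/2}(-1,y)$, $y\in B_1$, the volume element is $(1-|y|^2)^{-(N+1)/2}dy$.

A homogeneous function $U$ solves Eq.~\eqref{eq:main} in $\Gamma$ if and only if $\phi=U|_\Hy$ solves
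\begin{equation}\label{eq:ell}
A\phi=F(\phi),\qquad A:=-\Delta_\Hy+a(a+1-N).
\end{equation}
The spectrum of $-\Delta_\Hy$ starts at $\frac{(N-1)^2}{4}$, so $A$ is coercive on $H^1(\Hy)$. By subcritical elliptic regularity, solutions in $H^1(\Hy)$ are $C^2$ and tend to zero at infinity. The ODE profiles are
\[ \pm Q_z,\qquad Q_z:=\kappa c_z^{-a}. \]

From $\Delta_\Hy c_z=Nc_z$ and $|\nabla c_z|^2=c_z^2-1$ we obtain
\begin{equation}\label{eq:barrier}
Ac_z^{-\beta}=\mu_\beta c_z^{-\beta}+\beta(\beta+1)c_z^{-\beta-2},\qquad \mu_\beta:=(a-\beta)(a+\beta+1-N).
\end{equation}
Given finitely many points $z_j\in\Hy$, we write $c_j:=c_{z_j}$ and $\Pi_\beta:=\sum_jc_j^{-\beta}$.

\begin{lemma}\label{lem:barrier}
\begin{enumerate}
\item[(a)] Let $\frac{N-1}{2}<\beta<a$ and let $\phi\in H^1(\Hy)$ solve Eq.~\eqref{eq:ell}. Suppose $|\phi|\leq M$ everywhere and $|\phi|^{p-1}\leq\mu_\beta$ where $\min_jc_j\geq M$. Then $|\phi|\leq M^{1+\beta}\Pi_\beta$.
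\item[(b)] Let $\beta>a$, $\psi\in H^1(\Hy)$, and $|A\psi|\leq\Pi_\beta$. Then $|\psi|\leq C\Pi_a$, with $C$ independent of the points $z_j$ and of their number.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), the operator $A-\mu_\beta$ is coercive and $(A-\mu_\beta)\Pi_\beta\geq0$. Where $\pm\phi>M^{1+\beta}\Pi_\beta$ we have $\min_jc_j\geq M$, and hence $\pm(A-\mu_\beta)\phi\leq0$. Testing with $(\pm\phi-M^{1+\beta}\Pi_\beta)_+$ gives the claim. In (b), Eq.~\eqref{eq:barrier} yields $A\big(\frac{\beta(\beta+1)}{a(a+1)}\Pi_a-\Pi_\beta\big)\geq|\mu_\beta|\Pi_\beta$, and the weak maximum principle applies.
\end{proof}

\section{Blowup limits and preliminaries}

\subsection{Similarity coordinates}\label{sec:sim}
For $x\in\R^N$ set
\[ w_x(s,y):=e^{-as}u\big(T(x)-e^{-s},x+e^{-s}y\big). \]
Let $\alpha:=a-\frac{N-1}{2}>0$ and $\rho:=(1-|y|^2)^\alpha$, and let $\mc H$ be the space with norm
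\[ \|(f,g)\|_{\mc H}^2:=\int_{B_1}\big(f^2+|\nabla f|^2-(y\cdot\nabla f)^2+g^2\big)\rho\,dy. \]
By definition, $x\in\mc R_0$ if $x\in\mc R$ and $(w_x,\partial_sw_x)\to(\pm Q_z(-1,\cdot),0)$ in $\mc H$ as $s\to\infty$, for some $z\in\Hy$. We call $\pm$ the \emph{sign} of $x$. We use the following known results.

\begin{theorem}\label{thm:known}
Let $u$ be a blowup solution of Eq.~\eqref{eq:main}.
\begin{enumerate}
\item[(a)] \emph{(\cite{AM01,MZ16})} With $w=w_x$, the quantity
\[ E_x(s):=\int_{B_1}\Big(\tfrac12\big[w_s^2+|\nabla w|^2-(y\cdot\nabla w)^2+a(a+1)w^2\big]-\tfrac{|w|^{p+1}}{p+1}\Big)\rho\,dy \]
satisfies $E_x'=-2\alpha\int_{B_1}w_s^2(1-|y|^2)^{-1}\rho\,dy$.
\item[(b)] \emph{(\cite{MZ05}, see also \cite[Section 3.1]{MZ15})} If $x\in\mc R$, there is $\epsilon\in(0,1)$ such that, for large $s$, the pair $(w_x,\partial_sw_x)$ is bounded in $H^1\times L^2(B_{1+\epsilon})$ and bounded away from zero in $H^1\times L^2(B_1)$.
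\item[(c)] \emph{(\cite[Theorem 1]{MZ16})} If $x\in\mc R$ and $(w_x,\partial_sw_x)\to(\pm Q_z(-1,\cdot),0)$ in $\mc H$ along one sequence $s_n\to\infty$, then $x\in\mc R_0$.
\item[(d)] \emph{(\cite[Theorems 1 and 2]{MZ15})} The set $\mc R_0$ is open. On it, $T$ is $C^1$ and the sign is locally constant, and $z=z_0$ where $\nabla T=0$. If $x\in\mc R_0$, there is a ball about $x$ that lies in $\mc R_0$ for all data sufficiently close to those of $u$ in $H^1\times L^2$.
\end{enumerate}
\end{theorem}

\subsection{Crossing the lightcone}
From now on $N\in\{2,3\}$, except in the last paragraph of the paper. The retarded solution operator
\[ \mc KG(t):=\int_{-\infty}^t\frac{\sin((t-s)|\nabla|)}{|\nabla|}G(s)\,ds \]
is Lorentz invariant and preserves positivity. If $|G|\leq|t|^{-a-2}1_{\Gamma_1}$, then
\begin{equation}\label{eq:K}
|\mc KG|\lesssim|t|^{-a},\qquad\|\partial\mc KG(t)\|_{L^2}\lesssim|t|^{N/2-1-a}\qquad(t<0).
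\end{equation}
Note that $\frac N2-1-a<0$. For thin shells we have the improvement
\begin{equation}\label{eq:shell}
\mc K\big(|t|^{-a-2}1_{\Gamma_\epsilon\setminus\Gamma}\big)\lesssim\epsilon^{1/3}|t|^{-a}\quad\text{on }\Gamma_\epsilon,\qquad0<\epsilon\leq1.
\end{equation}
For $N=2$ this is H\"older's inequality, since the kernel has norm $C(t-s)^{1/3}$ in $L^{3/2}(\R^2)$. For $N=3$ it follows from Kirchhoff's formula. Indeed, if $1\leq|x|\leq1+\epsilon$, the set of $\omega\in S^2$ with $|x+s\omega|\geq1+s$ has measure $O(\epsilon(1+s^{-1}))$.

By a \emph{self-similar solution} we mean a homogeneous solution $U$ of Eq.~\eqref{eq:main} on some $\Gamma_\epsilon$, $\epsilon>0$, such that $U[-1]\in H^1\times L^2(B_{1+\epsilon})$, $|U|\lesssim|t|^{-a}$, and $U\not\equiv0$ in $\Gamma$.

\begin{lemma}\label{lem:ext}
Let $\phi\neq0$ solve Eq.~\eqref{eq:ell} with $|\phi|\lesssim c_{z_0}^{-a}$. Then $\phi$ is the restriction of a self-similar solution.
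\end{lemma}

\begin{proof}
Extend $\phi$ to a homogeneous function $U$ on $\Gamma$ and set $\ell:=\mc K(F(U)1_\Gamma)$. By \eqref{eq:K}, the function $\ell|_\Hy-\phi$ lies in $L^2(\Hy)$. It is annihilated by $A$, so $\ell=U$ in $\Gamma$. By \eqref{eq:shell}, for small $\epsilon$ the equation $U=\ell+\mc K(F(U)1_{\Gamma_\epsilon\setminus\Gamma})$ can be solved on $\Gamma_\epsilon\setminus\Gamma$ by contraction, among homogeneous functions with the norm $\sup|t|^a|U|$. Then $U=\mc K(F(U)1_{\Gamma_\epsilon})$ on $\Gamma_\epsilon$, and the energy is finite by \eqref{eq:K}.
\end{proof}

\begin{lemma}\label{lem:dev}
A self-similar solution $U$ has a maximal development on a set $D_U=\{t<T_U(x)\}$, where $T_U$ is $1$-Lipschitz and homogeneous of degree one. The origin is non-characteristic. On $D_U$ the solution is continuous and satisfies $U=\mc KF(U)$. If $N=2$ and $p\geq3$, it is $C^2$. Finally, there is a solution with compactly supported data that has blowup time $T_U(x)$ for $|x|\leq2$ and agrees with $U$ near this part of the blowup surface.
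\end{lemma}

\begin{proof}
For large $R$, the backward lightcone of a given point meets $\{t=-R\}$ inside $\Gamma_\epsilon$. Hence the developments of $U[-R]|_{B_{(1+\epsilon)R}}$, $R>0$, patch together to a maximal development, which is homogeneous by uniqueness. We have $T_U(0)=0$ because $\|U(t)\|_{L^6(B_{|t|})}=C|t|^{N/6-a}\to\infty$ as $t\to0-$. The origin is non-characteristic because $\Gamma_\epsilon\subset D_U$. For the last assertion take $R\geq10/\epsilon$ and multiply $U[-R]$ by a cutoff that is supported in $B_{R+10}$ and equals $1$ on $B_{R+9}$.

Suppose that $U[-1]\in H^k\times H^{k-1}(B_{1+\epsilon})$ and $F\in C^{k-1,1}_{\mathrm{loc}}$. Then $\nabla^kF(U(t))$ has $L^2$ norm $C|t|^{N/2-a-2-k}$ on the slices of $\Gamma_\epsilon$, which is integrable at $-\infty$. Apply the energy inequality to a spatial difference quotient of $\nabla^{k-1}U$, starting at time $-R$, and let $R\to\infty$. The initial term tends to zero, and we obtain $U[-1]\in H^{k+1}\times H^k$. This gives $H^2\times H^1$ in all cases and $H^4\times H^3$ if $p\geq3$. Persistence of regularity and Sobolev embedding yield the stated regularity on $D_U$.

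The function $U-\mc KF(U)$ is a free wave. On the slices of $\Gamma_\epsilon$, its energy and its supremum tend to zero as $t\to-\infty$. So it vanishes.
\end{proof}

By the last assertion of the lemma, Theorem \ref{thm:known} applies to self-similar solutions.

\subsection{Blowup limits}
Let $x_0\in\mc R$, $X_0:=(T(x_0),x_0)$, and $u_\lambda(X):=\lambda^au(X_0+\lambda X)$. Part (b) of the next lemma extends the rigidity theorem \cite[Theorem 4]{MZ15}, in the plane, from ODE profiles to arbitrary ones.

\begin{lemma}\label{lem:limit}
Let $\lambda_n\to0$ and let $\epsilon$ be as in Theorem \ref{thm:known}(b).
\begin{enumerate}
\item[(a)] Along a subsequence, $u_{\lambda_n}[t]\to U[t]$ in $H^1\times L^2(B_{(1+\epsilon)|t|})$, locally uniformly in $t<0$. In $\Gamma$, the solution $U$ is homogeneous and nonzero.
\item[(b)] If $N=2$, then $U$ is a self-similar solution.
\item[(c)] If $U$ is annihilated in $\Gamma$ by $N-1$ linearly independent constant vector fields, then $x_0\in\mc R_0$.
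\end{enumerate}
\end{lemma}

\begin{proof}
(a) The embedding $H^1\subset L^{2p}$ on balls is compact. By Theorem \ref{thm:known}(b) and Arzel\`a--Ascoli we may therefore assume that $F(u_{\lambda_n})$ converges in $L^2$ on the slices of $\Gamma_\epsilon$, locally uniformly in $t$. For large $n,m$, the energy inequality in $\Gamma_\epsilon$ gives
\[ \|\partial(u_{\lambda_n}-u_{\lambda_m})(t)\|_{L^2}\lesssim R^{N/2-1-a}+\int_{-R}^t\|F(u_{\lambda_n})-F(u_{\lambda_m})\|_{L^2}\,ds. \]
Letting $n,m\to\infty$ and then $R\to\infty$ proves convergence. The lower bound in Theorem \ref{thm:known}(b) shows that $U\neq0$ in $\Gamma$. Since $E_{x_0}$ is bounded, the dissipation in Theorem \ref{thm:known}(a) is integrable in $s$. Hence $X\cdot\partial U+aU=0$ in $\Gamma$.

(b) By scaling and Sobolev embedding, $\|F(U(t))\|_{L^q}\lesssim|t|^{2/q-2-a}$ on the slices of $\Gamma_\epsilon$ for $q=2,3$. Thus \eqref{eq:K} holds for $G=F(U)1_{\Gamma_\epsilon}$, by the energy inequality and H\"older's inequality. The free wave $U-\mc KG$ has zero energy in $\Gamma_\epsilon$, and its mean over the slices tends to zero as $t\to-\infty$. So it vanishes, and $|U|\lesssim|t|^{-a}$.

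Fix $\lambda,r>0$ and set $V:=U-\lambda^aU(\lambda\,\cdot)$. Then $V=0$ in $\Gamma$ and $|\Box V|\lesssim t^{-2}|V|$. For $t<-r/\epsilon$ let $e(t):=\|\partial V(t)\|_{L^2(B_{|t|+r})}$. Poincar\'e's inequality in the shell $|t|<|x|<|t|+r$ gives
\[ e(t)\leq e(-R)+Cr\int_{-R}^ts^{-2}e(s)\,ds. \]
Since $e(-R)\to0$, Gronwall's inequality yields $e=0$. As $r$ is arbitrary, $V=0$ in $\Gamma_\epsilon$.

(c) We have $\|U(t)\|_{L^6(B_{|t|})}\to0$ as $t\to-\infty$. So $U$ cannot be constant along a causal direction, and the vector fields span a spacelike subspace. Since $\alpha>0$ and $U(-1,\cdot)\in H^1(B_1)$, we have $U|_\Hy\in H^1(\Hy)$. After a Lorentz transform, $U$ depends only on $(t,x_1)$. Then $\psi(r):=U(-\cosh r,e_1\sinh r)$ tends to zero as $r\to\pm\infty$ and solves $-\psi''+a^2\psi=F(\psi)$. Hence $\psi=\pm\kappa\cosh^{-a}(r-r_0)$ and $U$ is an ODE profile. Now apply Theorem \ref{thm:known}(c).
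\end{proof}

If $u$ is itself homogeneous, then $(X_0+\lambda X)\cdot\partial u_\lambda+\lambda au_\lambda=0$. In that case every limit $U$ satisfies
\begin{equation}\label{eq:ray}
X_0\cdot\partial U=0.
\end{equation}

\section{Self-similar solutions in the plane}

In this section $N=2$ and $3\leq p<5$, that is, $\frac12<a\leq1$. We set $m:=a(1-a)\in[0,\frac14)$ and fix a self-similar solution $U$.

\subsection{Coordinates on a null plane}
We parametrize the plane $x_1-t=1$ by
\[ Y(\xi,\sigma):=\Big(-\frac{1+\xi^2+\sigma}{2},\frac{1-\xi^2-\sigma}{2},\xi\Big),\qquad\langle Y,Y\rangle=\sigma, \]
and put $h:=U\circ Y$. Thus $\sigma>0$ corresponds to the interior of the lightcone and $\sigma<0$ to its exterior. Eq.~\eqref{eq:main} becomes
\begin{equation}\label{eq:h}
4\sigma h_{\sigma\sigma}+(4a+2)h_\sigma+h_{\xi\xi}+F(h)=0.
\end{equation}
Since $U$ is homogeneous and $C^2$ near $\overline\Gamma\setminus\{0\}$, we have
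\begin{equation}\label{eq:hdecay}
|\partial_\xi^i\partial_\sigma^jh|\lesssim(1+\xi^2+|\sigma|)^{-a-j-i/2},\qquad i+j\leq2.
\end{equation}
This holds for all $\sigma\geq0$, and also for bounded negative $\sigma$ if $|\xi|$ is large.

\subsection{The trace on the lightcone}

\begin{lemma}\label{lem:trace}
The solution $U$ has no zero on $\partial\Gamma\setminus\{0\}$.
\end{lemma}

\begin{proof}
Otherwise we may assume $h(0,0)=0$ after a rotation. On the half-plane $z=\xi+i\eta$, $\eta>0$, the function $\phi:=\eta^ah(\xi,\eta^2)$ satisfies
\[ \phi_{\xi\xi}+\phi_{\eta\eta}+\eta^{-2}G'(\phi)=0,\qquad G(\phi):=\tfrac m2\phi^2+\tfrac1{p+1}|\phi|^{p+1}\geq0. \]
The vector field $Z:=|z|^{-2}(\xi,-\eta)$ corresponds to the holomorphic function $1/z$. Hence
\[ J:=(Z\cdot\nabla\phi)\nabla\phi-\tfrac12|\nabla\phi|^2Z+\eta^{-2}G(\phi)Z \]
satisfies
\[ \operatorname{div}J=G(\phi)\operatorname{div}(\eta^{-2}Z)=4|z|^{-4}G(\phi). \]
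We integrate over $\{r<|z|<R,\ \eta>\delta\}$. On the flat part of the boundary we have $\phi_\xi=O(\delta^a)$ and $\phi_\eta=O(\delta^{a-1})$, and the second component of $Z$ is $O(\delta)$. The flux there is $O(\delta^{2a-1})$ and disappears as $\delta\to0$.

Next, $h(0,0)=0$ and \eqref{eq:hdecay} give
\[ |\nabla\phi|+\eta^{-1}|\phi|\lesssim\eta^{a-1}\min\{|z|,|z|^{-2a}\}. \]
Since $2a-2>-1$, the fluxes through the two semicircles are $O(r^{2a})$ and $O(R^{-2a-2})$. We conclude that $\int|z|^{-4}G(\phi)=0$. Hence $U=0$ in $\Gamma$, a contradiction.
\end{proof}

Replacing $U$ by $-U$ if necessary, we assume from now on that $U>0$ on $\partial\Gamma\setminus\{0\}$.

\subsection{The exterior region}
We first show that $U$ blows up before it reaches the forward lightcone.

\begin{lemma}\label{lem:levine}
We have $T_U(x)<|x|$ for all $x\neq0$.
\end{lemma}

\begin{proof}
Otherwise $T_U(e_1)=1$ after a rotation. Then $T_U(x)\geq\lambda-|x-\lambda e_1|$ for all $\lambda>0$, so $T_U(x)\geq x_1$ and $h$ is defined on all of $\R^2$. By \eqref{eq:h} and \eqref{eq:hdecay}, the function
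\[ H(\sigma):=\int_\R\Big(2\sigma h_\sigma^2-\tfrac12h_\xi^2+\tfrac1{p+1}|h|^{p+1}\Big)d\xi \]
satisfies $H'=-4a\int h_\sigma^2\,d\xi$ and $H(+\infty)=0$. Thus $H(\sigma)\geq H(0)>0$ for $\sigma\leq0$.

Write $\sigma=-\tau^2$. Then $2\sigma h_\sigma^2=-\frac12h_\tau^2$ and
\begin{equation}\label{eq:EPD}
h_{\tau\tau}+\tfrac{2a}{\tau}h_\tau-h_{\xi\xi}=F(h).
\end{equation}
For $M(\tau):=\int h^2\,d\xi$ we find $M'(0)=0$ and
\[ M''+\tfrac{2a}{\tau}M'\geq(p+3)\int h_\tau^2\,d\xi+2(p+1)H(0). \]
In particular $M\gtrsim\tau^2$, so $f:=M^{-(p-1)/4}$ satisfies $f\lesssim\tau^{-1/a}$. Set $q:=-\tau^{2a}f'$. Using $(M')^2\leq4M\int h_\tau^2\,d\xi$ we obtain
\[ q'\gtrsim\tau^{2a}f^{1+2a}. \]
Hence $q$ is positive and increasing, and $f(\tau)=\int_\tau^\infty s^{-2a}q(s)\,ds\gtrsim\tau^{1-2a}q(\tau)$. For $\tau\geq1$ this yields both
\[ q\lesssim\tau^{2a-1-1/a}\leq1\qquad\text{and}\qquad q'\gtrsim\tau^{1+2a-4a^2}\geq\tau^{-1}, \]
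where we used $a\leq1$. These bounds are incompatible.
\end{proof}

Let $\Omega:=\{(\tau,\xi):\tau>0,\ Y(\xi,-\tau^2)\in D_U\}$. The points $\tau^{-1}Y(\xi,-\tau^2)$ lie on the hyperboloid $\langle X,X\rangle=-1$, where the induced metric is $\tau^{-2}(d\tau^2-d\xi^2)$. Therefore $\Omega$ contains the backward characteristic triangle of each of its points. On $\Omega$, the function $W:=\tau^ah$ satisfies
\[ \mc LW:=W_{\tau\tau}-W_{\xi\xi}+m\tau^{-2}W=\tau^{-2}F(W). \]
The Riemann function of the Euler--Poisson--Darboux operator $\mc L$ is
\[ \mathsf R={}_2F_1(a,1-a,1;-\zeta),\qquad\zeta=\frac{(\tau-\tau')^2-(\xi-\xi')^2}{4\tau\tau'}. \]
For $a=1$ it equals $1$. For $a<1$, Euler's integral represents it as an average of $(1+s\zeta)^{a-1}$ over $s\in(0,1)$. Hence $0<\mathsf R\leq1$ and $|\partial_\zeta\mathsf R|\leq1$ for $\zeta\geq0$.

Let $\Delta$ be the backward triangle of a point $P$, with base $[P_-,P_+]$ on $\{\tau'=\tau_0\}$. If $V$ is $C^1$ and $\mc LV$ is continuous, Riemann's formula reads
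\begin{equation}\label{eq:Riem}
2V(P)=V(P_-)+V(P_+)+\int_{P_-}^{P_+}\big(\mathsf R\,V_{\tau'}-\mathsf R_{\tau'}V\big)\,d\xi'+\iint_\Delta\mathsf R\,\mc LV.
\end{equation}

\begin{lemma}\label{lem:pos}
We have $W>0$ in $\Omega$.
\end{lemma}

\begin{proof}
Let $h_0(\tau,\xi)>0$ be the average of $h|_{\sigma=0}(\xi+\tau s)$ over $s\in(-1,1)$ with weight $(1-s^2)^{a-1}$. It solves Eq.~\eqref{eq:EPD} with zero right-hand side. The function $V:=W-\tau^ah_0$ satisfies $V=O(\tau^{a+2})$ and $V_\tau=O(\tau^{a+1})$ as $\tau\to0$. Since $\mathsf R_{\tau'}=O(\tau_0^{-2})$ on the base, we may let $\tau_0\to0$ in \eqref{eq:Riem}. This gives
\[ \tau^ah=\tau^ah_0+\tfrac12\iint_\Delta\mathsf R\,(\tau')^aF(h). \]
As $h>0$ at $\tau=0$, the function $h$ cannot have a first zero in any backward triangle.
\end{proof}

\begin{proposition}\label{prop:plane}
Every $x\neq0$ belongs to the set $\mc R_0$ of $U$.
\end{proposition}

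\begin{proof}
By \eqref{eq:ray} and Lemma \ref{lem:limit}(c) it suffices to show $x\in\mc R$. We may take $x=e_1$. By Lemma \ref{lem:levine}, the point $(T_U(e_1),e_1)$ is a positive multiple of $Y(0,-\tau_*^2)$ for some $\tau_*\in(0,\infty)$, and $(0,\tau_*)\times\{0\}\subset\Omega$. Let
\[ \Delta:=\{\tau\geq\tau_0,\ \tau+|\xi|\leq3\tau_*\}, \]
where $\tau_0\in(0,\tau_*)$ is so small that the base of $\Delta$ lies in $\Omega$.

We first prove a one-sided derivative bound in a spacelike direction. Write $\partial_\pm:=\partial_\tau\pm\partial_\xi$ and $b:=\tau^{-2}$. Fix $M\geq\tau_0^{-2}$ such that $M\geq1+|\partial_+W|+|\partial_-W|$ on the base. For large $\Lambda$ put
\[ \chi:=e^{\Lambda(\tau+\xi+3\tau_*+1)},\qquad\Theta:=M\chi\,e^{\tau-\xi+3\tau_*+1}, \]
\[ Z:=\chi\partial_+-\partial_-,\qquad J:=ZW+\Theta. \]
We have $\partial_+\partial_-Z=(Z+2\Lambda\chi)\partial_+\partial_-$ and $\partial_+\partial_-\Theta=4\Lambda\Theta$. By Lemma \ref{lem:pos},
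\[ \mc LJ-pbW^{p-1}J=\nu b(W^p-mW)+(4\Lambda+mb)\Theta-pbW^{p-1}\Theta, \]
where $\nu:=2\Lambda\chi-2(\chi-1)/\tau$ lies in $[\Lambda\chi,2\Lambda\chi]$ for large $\Lambda$. Since $W^p-mW\geq\frac12W^p-1$ and $W^{p-1}\leq1+W^p$, the right-hand side is at least
\[ bW^p\big(\tfrac12\Lambda\chi-p\Theta\big)+\big(4\Lambda\Theta-2\Lambda b\chi-pb\Theta\big). \]
On $\Delta$ we have $b\chi\leq\Theta\leq C\chi$, with $C$ independent of $\Lambda$. So both brackets are nonnegative for large $\Lambda$.

On the base, $\chi\leq J\leq C\chi$ and $J_\tau\geq(\Lambda-C)\chi$. On $\Delta$, the function $\mathsf R$ has a positive lower bound and $\mathsf R_{\tau'}$ is bounded. Thus the boundary terms in \eqref{eq:Riem} for $V=J$ are positive once $\Lambda$ is large. Since $\mc LJ\geq pbW^{p-1}J$, the function $J$ cannot have a first zero. We have shown that
\begin{equation}\label{eq:ZW}
ZW\geq-\Theta\quad\text{in }\Omega\cap\Delta.
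\end{equation}
The same argument applies after the reflection $\xi\mapsto-\xi$.

In $\Delta$, the integral curves of $Z$ have slope $\frac{d\tau}{d\xi}=\frac{\chi-1}{\chi+1}\in[\frac12,\delta]$ for some $\delta<1$. For $s\in[\tau_0,\tau_*]$, the backward integral curve from $(s,0)$ and its mirror image form a roof over the line $\tau=\tau_0$. Let $\mc T_s\subset\Delta$ be the closed region under this roof.

Suppose that $\mc T_s\not\subset\Omega$ for some $s<\tau_*$, and take the smallest such $s$. The part of $\mc T_s$ strictly below the roof lies in $\Omega$. There, \eqref{eq:ZW} gives $0<W\leq\max_{[\tau_0,s]}W(\cdot,0)+C$. Some point of the roof with $\tau>\tau_0$ lies on $\partial\Omega$. The cones over the two halves of the roof are spacelike hypersurfaces of $\R^{1+2}$, so the corresponding blowup point of $U$ is non-characteristic. But $U$ is bounded in its backward lightcone near the vertex, which contradicts Lemma \ref{lem:limit}(a).

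Hence $\Omega$ contains the part of $\mc T_{\tau_*}$ strictly below the roof. This shows that $e_1\in\mc R$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(i)}
Let $x_0\in\mc R$ and suppose that $x_n\to x_0$ with $x_n\neq x_0$ and $x_n\notin\mc R_0$. Put $\lambda_n:=|x_n-x_0|$. Along a subsequence, $(x_n-x_0)/\lambda_n\to\omega\in S^1$, and $u_{\lambda_n}$ converges to a self-similar solution $U$ as in Lemma \ref{lem:limit}. By Proposition \ref{prop:plane}, $\omega$ lies in the set $\mc R_0$ of $U$.

Take $R$ and the cutoff from the proof of Lemma \ref{lem:dev}. After multiplication by this cutoff, $u_{\lambda_n}[-R]$ converges to $U[-R]$ in $H^1\times L^2(\R^2)$. The blowup surfaces of $u_{\lambda_n}$ and $U$ lie in $\{|t|\leq|x|\}$, so the cutoff has no effect near them for $|x|\leq2$. By Theorem \ref{thm:known}(d), a fixed ball about $\omega$ lies in the set $\mc R_0$ of $u_{\lambda_n}$ for all large $n$. Thus $x_n\in\mc R_0$, a contradiction. \qed

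\medskip
The next result shows that the exceptional points cannot be removed. For a related analysis of radial profiles outside the lightcone when $N=p=3$, see \cite{BBMW10}.

\begin{proposition}\label{prop:conical}
For $N=2$ and $3\leq p<5$ there is a solution with $0\in\mc R$ and $T(x)=c|x|$ near $0$, where $c\neq0$.
\end{proposition}

\begin{proof}
Radial functions in $H^1(\Hy)$ embed compactly in $L^{p+1}(\Hy)$. The symmetric mountain pass theorem \cite{AR73} therefore gives a radial solution $\phi\notin\{0,\pm Q_{z_0}\}$ of Eq.~\eqref{eq:ell}. Lemma \ref{lem:barrier}(a) with $p\beta>a$, followed by Lemma \ref{lem:barrier}(b), shows that $|\phi|\lesssim c_{z_0}^{-a}$. Lemmas \ref{lem:ext} and \ref{lem:dev} yield a self-similar solution $|t|^{-a}w(|x|/|t|)$ with $T_U(x)=c|x|$.

Suppose $c=0$. Then $w\in C^2[0,\infty)$. By Proposition \ref{prop:plane} and Theorem \ref{thm:known}(d), $w(r_n)\to\pm\kappa$ for some $r_n\to\infty$. The function $V(w):=\frac{|w|^{p+1}}{p+1}-\frac{a(a+1)}{2}w^2$ is minimal exactly at $\pm\kappa$, and
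\[ (1-r^2)w''+\big(\tfrac1r-2(a+1)r\big)w'+V'(w)=0. \]
For $\Phi:=\frac12(1-r^2)(w')^2+V(w)-V(\kappa)$ we get $\Phi'=((2a+1)r-\frac1r)(w')^2\geq0$ on $[1,\infty)$. Also $\Phi(1)\geq0\geq\limsup\Phi(r_n)$. Hence $w\equiv\pm\kappa$ on $[1,\infty)$.

For $r<1$ we integrate $[r(1-r^2)^{a+1/2}w']'=-r(1-r^2)^{a-1/2}V'(w)$ over $[r,1]$. This gives $|w'(r)|\lesssim\max_{[r,1]}|w\mp\kappa|$ near $r=1$. So $w\equiv\pm\kappa$ near $1$, and thus everywhere. This contradicts the choice of $\phi$.
\end{proof}

\section{A profile with three rings}

From now on $N=3$ and $1<p<3$, that is, $a>1$.

\subsection{The reduced energy}
For $\eta>0$ set
\[ g(\eta):=(2\pi^2)^{-a}\sum_{n\in\Z}(n^2+\eta^2)^{-a},\qquad g_0:=(2\pi^2)^{-a}\sum_{n\neq0}|n|^{-2a}. \]
For $\theta=(b_0,b_1,\eta)$ define
\[ \Psi(\theta):=b_0-2b_1+\tfrac12g_0b_0^2+(g_0+g(2\eta))b_1^2-2g(\eta)b_0b_1. \]

\begin{lemma}\label{lem:Psi}
The field $\nabla\Psi$ has an isolated zero of index $-1$ in $(0,\infty)^3$.
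\end{lemma}

\begin{proof}
Write $g_1:=g(\eta)$, $g_2:=g(2\eta)<g_1$, and $d:=g_0(g_0+g_2)-2g_1^2$. If $d>0$, then $\Psi$ is strictly convex in $(b_0,b_1)\in\R^2$. Its minimizer and minimum are
\[ b_0=\frac{2g_1-g_0-g_2}{d},\qquad b_1=\frac{g_0-g_1}{d},\qquad\Psi_*(\eta)=\frac{4g_1-3g_0-g_2}{2d}. \]
The function $2g_1-g_0-g_2$ is positive for small $\eta$ and negative for large $\eta$. Let $\eta_2$ be its first zero. There $g_1<g_0$ and $d=2g_1(g_0-g_1)>0$. Since $d<0$ for small $\eta$, the function $d$ has a last zero $\eta_1$ before $\eta_2$.

On $[\eta_1,\eta_2)$ we have $2g_1^2\leq g_0(g_0+g_2)<2g_0g_1$, so $g_1<g_0$. Thus $b_0,b_1>0$ on $(\eta_1,\eta_2)$. At $\eta_1$ the numerator of $\Psi_*$ equals $-2(g_0-g_1)^2/g_0<0$, so $\Psi_*\to-\infty$ as $\eta\to\eta_1+$. At $\eta_2$ we have $b_0=0$, so $\Psi_*'(\eta_2)=2g'(2\eta_2)b_1^2<0$.

Hence the analytic function $\Psi_*$ has a strict local maximum in $(\eta_1,\eta_2)$, which is an isolated critical point. As $\Psi-\Psi_*$ is a positive definite quadratic form in the deviation from the minimizer, the index is $-1$.
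\end{proof}

Let $\Xi\subset(0,\infty)^3$ be a closed ball about this zero that contains no other one. Below, $k$ is a large integer, and all estimates are uniform in $k$ and $\theta\in\Xi$.

\subsection{The approximate solution}
Besides the center $z_0$, which gets the sign $e_0:=1$, we use $3k$ points $z_j=\gamma_j(-1,d_j)\in\Hy$. They are indexed by $j=(l,n)$ with $l\in\{-1,0,1\}$ and $n\in\Z/k\Z$. We set
\[ \gamma_j:=k^2b_{|l|}^{-1/a},\qquad e_j:=(-1)^l, \]
and let $d_j$ have longitude $2\pi n/k$ and latitude $2\pi l\eta/k$. Write $Q_j:=Q_{z_j}$ and $c_{ij}:=\langle z_i,z_j\rangle$.

For two ring points we have $c_{ij}=\gamma_i\gamma_j(\frac12|d_i-d_j|^2+O(k^{-4}))$. Suppose their indices differ by $(l,n)\neq0$, where $|n|\leq k/2$. Then $c_{ij}$ is comparable to $k^2(1+n^2)$, and for fixed $n$,
\[ c_{ij}=2\pi^2k^{-2}\gamma_i\gamma_j(n^2+l^2\eta^2)(1+o(1))\quad\text{in }C^1(\Xi). \]
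For all $i\neq j$ we have $|\nabla_\theta c_{ij}|\lesssim c_{ij}$. Summation and dominated convergence give
\begin{equation}\label{eq:sums}
\sum_{i<j}c_{ij}^{-\beta}\lesssim k^{1-2\beta}\quad(\beta>\tfrac12),\qquad
k^{2a-1}\sum_{i<j}e_ie_jc_{ij}^{-a}\to\Psi\quad\text{in }C^1(\Xi).
\end{equation}

On $\Hy$ we define
\[ \Sigma:=\sum_je_jQ_j,\quad\bar Q:=\max_jQ_j,\quad S:=\sum_jQ_j-\bar Q,\quad S_p:=\sum_jQ_j^p-\bar Q^p, \]
and the cells $V_i:=\{Q_i=\bar Q\}$. A change of $\eta$ moves the outer rings with hyperbolic speed of order $k$, so we only have $|\nabla_\theta Q_j|\lesssim kQ_j$. For this reason the errors must be smaller than the interaction energy $k^{1-2a}$ by more than a factor $k$.

\begin{lemma}\label{lem:err}
If $\beta>\frac12$ and $\mc J$ is any set of indices containing $0$, then
\begin{equation}\label{eq:overlap}
\sum_{j\in\mc J}c_j^{-\beta}\lesssim\max_{j\in\mc J}c_j^{-\beta}\quad\text{on }\Hy.
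\end{equation}
In particular $S\lesssim\bar Q$. Moreover, $\|S\|_{L^\infty}\to0$ and
\[ \mc E:=\int_\Hy\big(\bar Q^{p-1}S^2+\bar QS_p\big)=o(k^{-2a}). \]
\end{lemma}

\begin{proof}
For $y\in B_1$ let $\hat y:=(y,\sqrt{1-|y|^2})\in S^3$. At the point of $\Hy$ with coordinate $y$,
\begin{equation}\label{eq:lift}
c_j/c_0=\gamma_j(1-d_j\cdot y)\gtrsim k^2|\hat d_j-\hat y|^2\qquad(j\neq0).
\end{equation}
The points $\hat d_j$ have mutual distances $\gtrsim1/k$ and lie within $O(1/k)$ of the circle $S^1\times\{0\}$. So, apart from boundedly many, the $n$th closest to $\hat y$ has distance $\gtrsim n/k$. This proves \eqref{eq:overlap}. On $V_i$ we have $c_{ij}\leq2c_ic_j\leq2c_j^2$, whence $S\lesssim k^{1-a}\to0$.

For $z,z'\in\Hy$ and $c:=\langle z,z'\rangle$, integration in coordinates centered at $z$ gives
\begin{equation}\label{eq:conv}
\int_\Hy c_z^{\beta-2a-2}c_{z'}^{-\beta}=Cc^{-\beta}\int_{-1}^1(1-s^2)^a\big(1-s\sqrt{1-c^{-2}}\big)^{-\beta}ds.
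\end{equation}
Take $\beta=a+\frac34$. Then the right-hand side is $O(c^{-\beta})$. On $V_i$ we have $c_i\leq c_j$, and so
\[ c_i^{-a}c_j^{-a-2}\leq c_i^{-\beta}c_j^{\beta-2a-2},\qquad c_i^{-2}c_j^{-2a}\leq c_i^{\beta-2a-2}c_j^{-\beta}. \]
The first inequality and \eqref{eq:sums} give $\int\bar QS_p\lesssim k^{1-2\beta}=k^{-2a-1/2}$. The second and Minkowski's inequality give
\[ \sum_{i\neq0}\int_{V_i}\bar Q^{p-1}S^2\lesssim\sum_{i\neq0}\Big(\sum_{j\neq i}c_{ij}^{-\beta/2}\Big)^2\lesssim k^{1-2\beta}. \]

It remains to treat $V_0$. The squared distance from $\hat y$ to the circle is $2s$, where $s:=1-|(y_1,y_2)|$. By \eqref{eq:overlap} and \eqref{eq:lift} we have $S\lesssim(1+k^2s)^{1/2-a}Q_0$ on $V_0$. The measure $Q_0^{p+1}d\mathrm{vol}$ is a multiple of $(1-|y|^2)^{a-1}dy$. Integrating first in $y_3$, we obtain
\[ \int_{V_0}\bar Q^{p-1}S^2\lesssim\int_0^1s^{a-\frac12}(1+k^2s)^{1-2a}ds\lesssim k^{-2a-1}\log k+k^{2-4a}. \]
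This is $o(k^{-2a})$ because $a>1$.
\end{proof}

\subsection{Linear theory}
The kernel of $A-pQ_z^{p-1}$ in $H^1(\Hy)$ consists of the derivatives of $Q_z$ with respect to $z$, cf.~\cite{MZ16}. Indeed, in the coordinates $y$,
\[ c_0^{a+2}Ac_0^{-a}=-(\delta^{ij}-y^iy^j)\partial_i\partial_j+2(a+1)y\cdot\nabla+a(a+1). \]
This operator is symmetric for the weight $\rho$ and has a complete system of polynomial eigenfunctions. The eigenvalue in degree $n$ is $(n+a)(n+a+1)$, which equals $p\kappa^{p-1}=(a+1)(a+2)$ only for $n=1$.

For $v=(v_j)$ with $v_j\in T_{z_j}\Hy$, let $\dot Q_j$ be the derivative of $Q_z$ at $z_j$ in the direction $v_j$. We set
\[ Z(v):=\sum_je_j1_{\{\operatorname{dist}(\cdot,z_j)<1\}}\dot Q_j,\qquad L:=A-p\bar Q^{p-1}. \]
Let $H^\perp$ be the space of $\psi\in H^1(\Hy)$ with $\int\psi Z(v)=0$ for all $v$.

\begin{lemma}\label{lem:lin}
For large $k$ and $f\in H^{-1}(\Hy)$ there are unique $\psi\in H^\perp$ and $v$ with $L\psi=f+Z(v)$. They satisfy $\|\psi\|_{H^1}\lesssim\|f\|_{H^{-1}}$.
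\end{lemma}

\begin{proof}
By the Fredholm alternative it suffices to prove the estimate. For a single point $z_j$ it follows from the description of the kernel.

Let $\chi_j$ be cutoffs that equal $1$ within distance $\frac14\log k$ of $z_j$ and vanish beyond distance $\frac12\log k$, with $|\nabla\chi_j|+|\Delta_\Hy\chi_j|\lesssim1/\log k$. The points $z_j$ have mutual distances at least $2\log k-C$. So the supports are disjoint and $\bar Q=Q_j$ on $\operatorname{supp}\chi_j$. The one-point estimate gives
\[ \|\chi_j\psi\|_{H^1}\lesssim\|\chi_jf\|_{H^{-1}}+(\log k)^{-1}\|\psi\|_{H^1(\operatorname{supp}\chi_j)}. \]
On the support of $\chi_\infty:=1-\sum\chi_j$ the potential is $o(1)$. Coercivity of $A$ gives the same bound for $\chi_\infty\psi$. By duality, $\sum_j\|\chi_jf\|_{H^{-1}}^2\lesssim\|f\|_{H^{-1}}^2$. We sum the squares and absorb the last terms.
\end{proof}

\subsection{Solution of the nonlinear equation}

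\begin{proposition}\label{prop:rings}
For every large $k$ there are $\theta\in\Xi$ and a solution $\phi$ of Eq.~\eqref{eq:ell} such that
\begin{equation}\label{eq:pointwise}
|\phi-\Sigma|\leq o(1)\sum_jQ_j\quad\text{on }\Hy.
\end{equation}
\end{proposition}

\begin{proof}
We first solve the modified equation
\begin{equation}\label{eq:mod}
A\phi-F(\phi)=Z(v),\qquad\phi=\Sigma+\psi,\quad\psi\in H^\perp.
\end{equation}
It is equivalent to $L\psi=\mc N(\psi)+Z(v)$, where $\mc N(\psi):=F(\Sigma+\psi)-A\Sigma-p\bar Q^{p-1}\psi$. We have $|\mc N(0)|\lesssim\bar Q^{p-1}S$, so $\|\mc N(0)\|_{L^2}^2\lesssim\mc E$. The derivative of $\mc N$ is multiplication by $F'(\Sigma+\psi)-F'(\bar Q)$. Since $\big||\Sigma|-\bar Q\big|\leq S\to0$ uniformly, its norm from $H^1$ to $H^{-1}$ is $o(1)$ when $\|\psi\|_{H^1}=o(1)$. By Lemma \ref{lem:lin} and the contraction principle there is a unique small solution. It depends continuously on $\theta$ and satisfies $\|\psi\|_{H^1}^2\lesssim\mc E$.

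Next we choose $\theta$. Let $\partial_\theta$ be one of the three partial derivatives, and set $\Sigma_i:=\Sigma-e_iQ_i$. On $V_i$ we have
\begin{gather*}
A\Sigma=e_iQ_i^p+O(S_p),\qquad\partial_\theta\Sigma=e_i\partial_\theta Q_i+O(kS)=O(k\bar Q),\\
A\partial_\theta\Sigma=pQ_i^{p-1}\partial_\theta\Sigma+O(k\bar Q^{p-1}S).
\end{gather*}
With $r:=\Sigma_i+\psi$ we also have
\[ Q_i\big|F(\phi)-e_iQ_i^p-pQ_i^{p-1}r\big|\lesssim Q_i^{p-1}r^2+|r|^{p+1}. \]
This is Taylor's formula if $|r|\leq\frac12Q_i$, and it is trivial otherwise. Since $|r|\leq S+|\psi|$ on $V_i$, we obtain
\[ \int Z(v)\,\partial_\theta\Sigma=-\sum_ie_i\int_{V_i}\partial_\theta(Q_i^p)\,\Sigma_i+O(k\mc E). \]
Replacing each $V_i$ by $\Hy$ costs $O(k\int\bar QS_p)$. The integral $\int Q_z^pQ_{z'}$ is a function $I$ of $\langle z,z'\rangle$. Thus
\[ \int Z(v)\,\partial_\theta\Sigma=-\partial_\theta\sum_{i<j}e_ie_jI(c_{ij})+O(k\mc E). \]

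Now use \eqref{eq:conv} with $\beta=a$. As $c\to\infty$, the $s$-integral tends to a positive limit and its $c$-derivative is $O(c^{-3}\log c)$. Hence $I'(c)=-aI_0c^{-a-1}(1+o(1))$ with $I_0>0$. By \eqref{eq:sums} and Lemma \ref{lem:err},
\[ \int Z(v)\,\nabla_\theta\Sigma=-I_0k^{1-2a}\big(\nabla\Psi(\theta)+o(1)\big). \]
By Lemma \ref{lem:Psi} and degree theory, the left-hand side vanishes for some $\theta\in\Xi$.

We claim that $v=0$ for this $\theta$. The configuration is invariant under the rotation by $2\pi/k$ about the $x_3$-axis and under the reflections in $x_2$ and $x_3$. By uniqueness, so is $v$. Therefore $v$ vanishes at the center, is radial on the middle ring, and lies in the meridian planes on the outer rings. Such invariant fields form a three-dimensional space, spanned by the three fields $(\partial_\theta z_j)_j$. Hence
\[ 0=\int Z(v)\sum_je_j\dot Q_j\geq C^{-1}\sum_j|v_j|^2-C\sum_{i\neq j}c_{ij}^{-a}|v_i||v_j|, \]
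and \eqref{eq:sums} forces $v=0$. So $\phi$ solves Eq.~\eqref{eq:ell}.

It remains to prove \eqref{eq:pointwise}. The function $\phi$ is bounded in $H^1$ on unit balls, uniformly in $k$, and hence in $C^1(\Hy)$. It follows that $\psi\to0$ and $A\psi=F(\phi)-A\Sigma\to0$ uniformly. Choose $\beta\in(1,a)$ and $\beta'$ with $a<\beta'<p\beta$. Lemma \ref{lem:barrier}(a) gives $|\phi|\lesssim\Pi_\beta$. By \eqref{eq:overlap} we get $|A\psi|\lesssim\max_jc_j^{-p\beta}$, and interpolation yields $|A\psi|\leq o(1)\Pi_{\beta'}$. Now Lemma \ref{lem:barrier}(b) applies.
\end{proof}

\section{Characteristic rays}

By Proposition \ref{prop:rings} and Lemma \ref{lem:ext} we obtain self-similar solutions $U_k$ in $\R^{1+3}$.

\subsection{Both signs occur on the blowup surface}
For a point $X$ let $K_X$ be its closed solid backward lightcone with $\Gamma$ removed.

\begin{lemma}\label{lem:volterra}
Suppose that $0\leq f\lesssim(1+|t|)^{-a}$ and $f\lesssim\mc K\big((1+|t|)^{-2}f1_{K_X}\big)$ on $K_X$. Then $f=0$ on $K_X$.
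\end{lemma}

\begin{proof}
For large $R$ we have $K_X\cap\{t\leq-R\}\subset\Gamma_{C/R}\setminus\Gamma$. By \eqref{eq:shell}, the supremum of $|t|^af$ over this set is at most half of itself, so it is zero. Gronwall's inequality in $t$ finishes the proof.
\end{proof}

\begin{lemma}\label{lem:signs}
Let $k$ be large and $e\in\{1,-1\}$. There is a nonzero point on the blowup surface of $U_k$ near which $eU_k\geq0$.
\end{lemma}

\begin{proof}
Choose a ring point $z_i$ with $e_i=e$. Apply a Lorentz transform that takes $z_i$ to $(-1,0)$, and multiply $U_k$ by $e$. We keep the names of all transformed objects, so that $Q:=Q_i=\kappa(-t)^{-a}$.

For $j\neq i$ we now have $z_j=c_{ij}(-1,\tilde d_j)$. The identity $\langle z_0,z_j\rangle=c_{i0}c_{ij}(1-\tilde d_0\cdot\tilde d_j)$ shows that $1-\tilde d_0\cdot\tilde d_j\lesssim k^{-2}$. After a rotation, $\tilde d_j$ therefore converges to a fixed unit vector $\omega$, uniformly in $j\neq i$.

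Let $K:=K_{(1/2,-\omega)}$. On $K$ we have $|x|\leq|t|+\frac32$ and $-t-\omega\cdot x\geq\frac12$. For $t\leq0$, the inequalities $|x|\geq|t|$ and $|x+\omega|\leq|t|+\frac12$ also give $\omega\cdot x\leq\frac12|t|$. Hence $-t-\omega\cdot x\gtrsim1+|t|$ on $K$, and for large $k$,
\begin{equation}\label{eq:far}
c_j\gtrsim c_{ij}(1+|t|)\quad\text{on }K,\qquad j\neq i.
\end{equation}

By Lemma \ref{lem:dev},
\begin{equation}\label{eq:split}
U_k=\ell_k+\mc K\big(F(U_k)1_K\big)\quad\text{on }K\cap D_{U_k},\qquad\ell_k:=\mc K\big(F(U_k)1_\Gamma\big).
\end{equation}
Likewise $Q=\ell+\mc K(Q^p1_K)$ on $K\cap\{t<0\}$, where $\ell:=\mc K(Q^p1_\Gamma)$. The function $\ell$ is homogeneous and lower semicontinuous. It is positive on $\{t<|x|\}$, since the backward lightcone of such a point meets $\Gamma$. Thus $\ell\gtrsim(1+|t|)^{-a}$ on $K$.

By \eqref{eq:pointwise} and \eqref{eq:overlap}, for each $\delta>0$ we have
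\[ |F(U_k)-Q^p|\leq(\delta+o(1))Q^p+C_\delta\sum_{j\neq i}Q_j^p\quad\text{in }\Gamma. \]
Where $c_j>0$ we have $\mc K(Q_j^p1_\Gamma)\leq\mc K(Q_j^p)=Q_j$. By \eqref{eq:far}, the sum of these terms over $j\neq i$ is $O(k^{-2a}(1+|t|)^{-a})$ on $K$. Consequently,
\[ \ell_k=(1+o(1))\,\ell>0\quad\text{uniformly on }K. \]
By \eqref{eq:split}, the negative part $f$ of $U_k$ satisfies $f\leq\mc K(f^p1_K)$. Applying Lemma \ref{lem:volterra} at each $X\in K\cap D_{U_k}$, we find that $U_k\geq0$ on $K\cap D_{U_k}$.

We claim that $X_1:=(\frac14,-\omega)\notin D_{U_k}$ for large $k$. Suppose this fails along a subsequence. The spacetime ball $\mc B$ of radius $\frac1{10}$ about $(0,-\omega)$ lies in $K_{X_1}$, so $\Box U_k=U_k^p$ and $U_k\geq0$ there. Let $\chi\in C_c^\infty(\mc B)$ be nonnegative and equal to $1$ near the center. Testing with $\chi^{a+2}$ and using H\"older's inequality gives
\begin{equation}\label{eq:test}
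\int U_k^p\chi^{a+2}\lesssim1.
\end{equation}
By Fatou's lemma, $\bar U:=\liminf U_k$ satisfies $\bar U\geq\ell+\mc K(\bar U^p1_K)$ on $K_{X_1}$. On $K_{X_1}\cap\{t<0\}$, the function $f:=(Q-\bar U)_+$ therefore obeys $f\leq\mc K(pQ^{p-1}f1_K)$. Lemma \ref{lem:volterra} shows that $\bar U\geq Q$ there. But $Q^p$ is not integrable near $t=0$, which contradicts \eqref{eq:test}.

Since $(-1,-\omega)\in D_{U_k}$, the segment from this point to $X_1$ meets the blowup surface at an interior point of $K$. We undo the Lorentz transform to conclude.
\end{proof}

\subsection{Dimension reduction}

\begin{lemma}\label{lem:count}
For a self-similar solution in $\R^{1+3}$, the set $S^2\cap(\mc R\setminus\mc R_0)$ is countable.
\end{lemma}

\begin{proof}
For $x\in\mc R$ the limit $E_x(\infty)$ exists and is finite, by Theorem \ref{thm:known}(a) and (b). Suppose the set is uncountable. Then the graph of $x\mapsto E_x(\infty)$ over it has a non-isolated point. So the set contains points $x_0$ and $x_n\neq x_0$ with $x_n\to x_0$ and $E_{x_n}(\infty)\to E_{x_0}(\infty)$.

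Since $x_0\in\mc R$, we have $E_{x_n}(s)\to E_{x_0}(s)$ for each fixed large $s$. By monotonicity,
\begin{equation}\label{eq:nodiss}
E_{x_n}(s_n)-E_{x_n}(\infty)\to0\quad\text{whenever }s_n\to\infty.
\end{equation}
Let $X_n:=(T(x_n),x_n)$ and $\lambda_n:=|x_n-x_0|$. Along a subsequence, $(X_n-X_0)/\lambda_n$ converges to a vector $Y$, and the rescalings about $X_0$ converge to a limit $U$ as in Lemma \ref{lem:limit}.

By \eqref{eq:nodiss} and Theorem \ref{thm:known}(a), we have $(X-Y)\cdot\partial U+aU=0$ in $\Gamma\cap(Y+\Gamma)$. As $U$ is homogeneous in $\Gamma$, this gives $Y\cdot\partial U=0$ on that set, and hence in all of $\Gamma$. Also $X_0\cdot\partial U=0$ by \eqref{eq:ray}. The spatial parts of $X_0$ and $Y$ are orthogonal unit vectors. Lemma \ref{lem:limit}(c) yields $x_0\in\mc R_0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(ii)}
Let $N=3$ and fix a large $k$. Suppose that $U_k$ has no characteristic point on $S^2$. By Lemma \ref{lem:count}, the set $S^2\cap\mc R_0$ has countable complement in $S^2$. It is therefore dense and connected. By Theorem \ref{thm:known}(d) the sign is constant on it. By Lemma \ref{lem:signs} and homogeneity both signs occur, a contradiction.

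Hence some $\omega\in S^2$ is characteristic, and by homogeneity so is $\lambda\omega$ for every $\lambda>0$. By Lemma \ref{lem:dev}, the origin is non-characteristic and the same blowup surface over $|x|\leq2$ arises from compactly supported data.

Finally, let $N\geq4$ and $p<\frac{N+3}{N-1}$. Then $p<3$, so the three-dimensional data just constructed are available. Regard them as functions of $(x,x')\in\R^3\times\R^{N-3}$, and multiply by a cutoff in $x'$ that equals $1$ on a sufficiently large ball. By uniqueness and finite speed of propagation, the resulting solution does not depend on $x'$ in the domain of dependence of that region. Its blowup time is therefore $T_{U_k}(x)$ for $|x|\leq2$ and $|x'|\leq1$. Thus $(0,0)$ is non-characteristic, and $(\lambda\omega,0)$ is characteristic for all $\lambda\in(0,1]$. \qed

\begin{thebibliography}{99}

\bibitem{Ali95} S.~Alinhac, \emph{Blowup for nonlinear hyperbolic equations}, Birkh\"auser, Boston, 1995.

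\bibitem{AR73} A.~Ambrosetti and P.~H.~Rabinowitz, Dual variational methods in critical point theory and applications, \emph{J. Funct. Anal.} 14 (1973).

\bibitem{AM01} C.~Antonini and F.~Merle, Optimal bounds on positive blow-up solutions for a semilinear wave equation, \emph{Int. Math. Res. Not.} (2001).

\bibitem{BBMW10} P.~Bizo\'n, P.~Breitenlohner, D.~Maison, and A.~Wasserman, Self-similar solutions of the cubic wave equation, \emph{Nonlinearity} 23 (2010).

\bibitem{CF86} L.~A.~Caffarelli and A.~Friedman, The blow-up boundary for nonlinear wave equations, \emph{Trans. Amer. Math. Soc.} 297 (1986).

\bibitem{CMZ19} T.~Cazenave, Y.~Martel, and L.~Zhao, Solutions with prescribed local blow-up surface for the nonlinear wave equation, arXiv:1904.03893.

\bibitem{DMPP11} M.~del Pino, M.~Musso, F.~Pacard, and A.~Pistoia, Large energy entire solutions for the Yamabe equation, \emph{J. Differential Equations} 251 (2011).

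\bibitem{Fed70} H.~Federer, The singular sets of area minimizing rectifiable currents with codimension one and of area minimizing flat chains modulo two with arbitrary codimension, \emph{Bull. Amer. Math. Soc.} 76 (1970).

\bibitem{KL26} I.~Kadar and W.~Li, Scattering and stability for ODE-type blow-up surfaces for focusing nonlinear wave equations, arXiv:2602.02715.

\bibitem{Lev74} H.~A.~Levine, Instability and nonexistence of global solutions to nonlinear wave equations of the form $Pu_{tt}=-Au+\mc F(u)$, \emph{Trans. Amer. Math. Soc.} 192 (1974).

\bibitem{MM26} A.~Manna and B.~B.~Manna, Existence and non-existence of nonradial solutions to an elliptic equation on hyperbolic space with critical and subcritical nonlinearities, arXiv:2606.25683.

\bibitem{MeMu20} M.~Medina and M.~Musso, Doubling nodal solutions to the Yamabe equation in $\R^n$ with maximal rank, arXiv:2001.03548.

\bibitem{MZ05} F.~Merle and H.~Zaag, On growth rate near the blow-up surface for semilinear wave equations, \emph{Int. Math. Res. Not.} (2005).

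\bibitem{MZ07} F.~Merle and H.~Zaag, Existence and universality of the blow-up profile for the semilinear wave equation in one space dimension, \emph{J. Funct. Anal.} 253 (2007).

\bibitem{MZ08} F.~Merle and H.~Zaag, Openness of the set of non-characteristic points and regularity of the blow-up curve for the 1D semilinear wave equation, \emph{Comm. Math. Phys.} 282 (2008).

\bibitem{MZ11} F.~Merle and H.~Zaag, Blow-up behavior outside the origin for a semilinear wave equation in the radial case, \emph{Bull. Sci. Math.} 135 (2011), arXiv:1102.1328.

\bibitem{MZ15} F.~Merle and H.~Zaag, On the stability of the notion of non-characteristic point and blow-up profile for semilinear wave equations, \emph{Comm. Math. Phys.} 333 (2015), arXiv:1309.7760.

\bibitem{MZ16} F.~Merle and H.~Zaag, Dynamics near explicit stationary solutions in similarity variables for solutions of a semilinear wave equation in higher dimensions, \emph{Trans. Amer. Math. Soc.} 368 (2016), arXiv:1309.7756.

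\bibitem{MZ18} F.~Merle and H.~Zaag, Blow-up solutions to the semilinear wave equation with a stylized pyramid as a blow-up surface, \emph{Comm. Pure Appl. Math.} 71 (2018), arXiv:1610.05637.

\bibitem{Zaa26} H.~Zaag, Soliton resolution at blow-up for the subconformal nonlinear wave equation, arXiv:2609.17245.

\end{thebibliography}

\end{document}
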